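# Sharp Sobolev regularity and stability for the Monge–Ampère equation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that strictly convex solutions of $\lambda\le\det D^2u\le\Lambda$ have Hessian locally in weak $L^P$, where $P=(\sqrt\Lambda+\sqrt\lambda)/(\sqrt\Lambda-\sqrt\lambda)$. This exponent is optimal and does not depend on the dimension. The same estimate holds for the complex Monge–Ampère equation on every compact Kähler manifold. We also prove the second order stability theorem of De Philippis and Figalli in the optimal range of Sobolev spaces, with the optimal rate.

## 1. Introduction

Throughout, $n\ge2$, $0<\lambda<\Lambda$, and
$$
\kappa=\sqrt{\Lambda/\lambda},\qquad P=\frac{\kappa+1}{\kappa-1}=\frac{\sqrt\Lambda+\sqrt\lambda}{\sqrt\Lambda-\sqrt\lambda}.
$$
Let $\Omega\subset\mathbb R^n$ be a bounded convex domain, and let $u\in C(\overline\Omega)$ be the convex Alexandrov solution of
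$$
\det D^2u=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \lambda\le f\le\Lambda. \tag{1.1}
$$

### Previous results

Caffarelli [C2] proved that, for given $p$, $u\in W^{2,p}_{\rm loc}$ if $\Lambda/\lambda$ is sufficiently close to $1$, depending on $n$ and $p$. Wang [W] showed that every $p>1$ fails for some ratio $\Lambda/\lambda$. For an arbitrary ratio, De Philippis and Figalli [DF1] proved $u\in W^{2,1}_{\rm loc}$. De Philippis–Figalli–Savin [DFS] and Schmidt [S] improved this to $W^{2,1+\varepsilon}_{\rm loc}$ for a small $\varepsilon(n,\lambda,\Lambda)>0$. In [DF2] it is shown, without a rate, that $L^1$ convergence of the densities implies strong convergence of the solutions in $W^{2,p}_{\rm loc}$ for $p<1+\varepsilon$.

The question of the optimal exponent is raised in [DF3, §5.2]. Lu, Yan, Yu and Zhou [LYYZ] recently settled it for $n=2$: the Hessian is locally in weak $L^P$, and this is sharp. Their proof uses the partial Legendre transform, which gives a linear uniformly elliptic equation only in the plane. To our knowledge, for $n\ge3$ and an arbitrary ratio, [DFS, S] remained the best result.

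For the complex equation, Chen–He [CH] obtained second order estimates on compact Kähler manifolds when $\log f\in W^{1,q}$, $q>2n$. Cheng–Xu [CX] proved interior $W^{2,p}$ estimates for small perturbations of smooth solutions. For positive Hölder densities, $C^{2,\alpha}$ regularity was recently proved by Li–Wang–Zheng [LWZ] on compact Kähler manifolds and by Huang–Zhang [HZ] for the Dirichlet problem. We know of no earlier $W^{2,p}$ estimate for measurable densities with an arbitrary ratio $\Lambda/\lambda$.

### New results

**Theorem A.** *Let $u$ solve (1.1) and let $\Omega'\Subset\Omega$. Then $u\in W^{2,p}(\Omega')$ for all $1\le p<P$, and*
$$
|\{x\in\Omega':|D^2u(x)|>\tau\}|\le C\tau^{-P}\qquad\text{for all }\tau>0.
$$
*The constant depends only on $n,\lambda,\Lambda$, $\operatorname{diam}\Omega$ and $\operatorname{dist}(\Omega',\partial\Omega)$.*

**Theorem B.** *Let $(X,\omega)$ be a compact connected Kähler manifold of complex dimension $n$. Let $u$ be a bounded $\omega$-plurisubharmonic solution of*
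$$
(\omega+i\partial\bar\partial u)^n=f\omega^n,\qquad \sup_Xu=0,\qquad\lambda\le f\le\Lambda .
$$
*Then $u\in W^{2,p}(X)$ for all $1\le p<P$, and $\|\nabla^2u\|_{L^{P,\infty}(X)}\le C(X,\omega,\lambda,\Lambda)$.*

**Theorem C.** *Let $u,\tilde u$ solve (1.1) with densities $f,\tilde f$. For $\Omega'\Subset\Omega$ and $1\le p<P$,*
$$
\|D^2u-D^2\tilde u\|_{L^p(\Omega')}\le C\,\|f-\tilde f\|_{L^1(\Omega)}^{\frac1p-\frac1P},
$$
*where $C$ depends only on $p$ and the quantities in Theorem A.*

All three theorems are optimal for every $n\ge 2$ and every ratio $\Lambda/\lambda$ (Section 8). Weak $L^P$ cannot be replaced by $L^P$, and the exponent $1/p-1/P$ cannot be increased.

Applied on sections, Theorem A covers every strictly convex Alexandrov solution of $\lambda\le\det D^2u\le\Lambda$. By [C3], this includes the potential of the quadratic optimal transport between densities $\rho_1,\rho_2$ on bounded domains, when the target is convex and $\lambda\le\rho_1(x)/\rho_2(y)\le\Lambda$. In that setting the convergence of optimal maps in [DF2, Theorem 1.2] therefore holds in $W^{1,p}_{\rm loc}$ for every $p<P$.

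### Method

We deform the solution by a smoothed version of the flow
$$
u_t=\frac{\det D^2u-1}{\max(\det D^2u,\,1)},
$$
which preserves the bounds $1/\kappa\le\det D^2u\le\kappa$. We construct a function $B$, comparable to $u_{11}^p$ when $p<P$, whose integral *increases* along the flow up to lower order terms. The initial value of this integral is then controlled by its later values, and these are controlled by parabolic smoothing.

The function $B$ is modelled on Burkholder's function [B] and its representation as a superposition of weak-type functions [BM]. In the plane, its integrand corresponds to the quadratic truncation in [LYYZ]. The weights in Section 4 are of the kind used by Pogorelov and Yau. Integral estimates for the complex Laplacian appear in [CH], and along an auxiliary flow in [HZ]. The main new ingredient is the monotonicity inequality of Proposition 5.

Standard facts about Alexandrov solutions are taken from [F].

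## 2. Two functions of two variables

Fix $1<p\le P$ and $\tau\in(0,\infty]$, and set
$$
w(s)=\min(s,\tau)^{p-1},\qquad M(s)=\int_0^s r\,w(r)\,dr .
$$
For $(\alpha,\beta)\in\mathbb R^2$ write
$$
a=e^\alpha,\quad b=e^\beta,\quad \ell=\alpha+\beta,\quad m=\max(a,1/b),\quad \phi=e^{-|\ell|},\quad E=1-\phi,
$$
$$
G=bM(m),\qquad \theta=\frac{m^2w(m)}{M(m)},\qquad \gamma=\frac2{M(m)}\int_0^m\frac{M(s)}s\,ds .
$$
Define
$$
B=\int_0^m(s-a)\Big(b-\frac1s\Big)w(s)\,ds,\qquad H=(\gamma-E)\,G .
$$

**Lemma 1.** *The function $B$ is $C^2$, the function $H$ is $C^1$, and*
$$
\begin{aligned}
d(aB_a-B)&=-G\,\big(d\beta+\theta E\,\mathbf 1_{\{\ell>0\}}\,d\alpha\big),\\
e^\ell\,d(B_b/a)&=-G\,\big(d\alpha+\theta E\,\mathbf 1_{\{\ell<0\}}\,d\beta\big),\\
dH&=H\,d\beta+G\big[(2-\theta E)\,d\log m-\phi\,d|\ell|\big].
\end{aligned}\tag{2.1}
$$
*At $\ell=0$ the last bracket is evaluated from either side. On the strip $|\ell|\le\log\kappa$ the following hold, with positive constants depending only on $p$ and $\kappa$.*

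1. *$E\le\gamma\le2/\theta\le1$. In particular $0\le H\le G$.*
2. *$B\ge0$ and $B+|aB_a|+|bB_b|+G\le Ca^p$.*
3. *If $p<P$ and $\tau=\infty$, then $B\ge ca^p$.*
4. *If $a\ge2\kappa\tau$, then $B\ge c\,\tau^{p-1}a$.*

*Proof.* The integrand of $B$ vanishes at $s=m$. Hence
$$
aB_a-B=\int_0^m(1-bs)\,w(s)\,ds,\qquad \frac{B_b}a=\int_0^m\Big(\frac sa-1\Big)w(s)\,ds .
$$
Differentiate these expressions and $H$, using $m=a$ for $\ell>0$ and $m=1/b$ for $\ell<0$. This gives (2.1) off the line $\ell=0$. The right sides extend continuously across that line, because $E=0$ there and $2\log m-|\ell|=\alpha-\beta$. This proves the regularity assertions.

On the strip, $E\le1-1/\kappa=2/(P+1)$. Direct computation gives
$$
\frac2\theta=1-\frac{p-1}{p+1}\min\Big(1,\frac{\tau^2}{m^2}\Big).
$$
This is a nondecreasing function of $m$ with values in $[2/(p+1),1]$. The number $\gamma$ is its average over $(0,m)$ with respect to $dM$. This proves (1).

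The upper bounds in (2) follow from $w(s)\le s^{p-1}$, since $a$, $1/b$ and $m$ are comparable on the strip.

Let $B_\infty$ denote $B$ for $\tau=\infty$, and put $\kappa_p=\frac{p+1}{p-1}\ge\kappa$. Then
$$
p(p+1)B_\infty=\begin{cases}a^p(\kappa_p-e^\ell),&\ell\ge0,\\ b^{-p}(\kappa_pe^\ell-1),&\ell\le0.\end{cases}
$$
So $B_\infty\ge0$ on the strip, and (3) holds.

For general $\tau$, let $\varrho(s)=w(s)/s^{p-1}$, which is nonincreasing, and let $m'=\min(a,1/b)\ge a/\kappa$. Then
$$
B=\varrho(m')B_\infty+\int_0^m a\Big(1-\frac sa\Big)(1-bs)\big(\varrho(s)-\varrho(m')\big)s^{p-2}\,ds .
$$
The integrand is nonnegative on both $(0,m')$ and $(m',m)$, so $B\ge0$. If $a\ge2\kappa\tau$, then $m'\ge2\tau$, and on $(0,\tau)$ the integrand is at least $\frac14(1-2^{1-p})\,a\,s^{p-2}$. This gives (4). ∎

## 3. The flow

Theorems A and B will follow by approximation from two smooth situations, which we treat together.

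**Real case.** Multiplying the solution by a constant, we assume $1/\kappa\le f\le\kappa$. The domain $\Omega$ is smooth and uniformly convex, and contains $0$. The function $u_0\in C^\infty(\overline\Omega)$ solves (1.1), and $f=1$ near $\partial\Omega$. For a function $u$ with positive Hessian, put
$$
g=D^2u,\qquad \ell=\log\det D^2u,\qquad h=u_{11},\qquad \Pi=\frac{e_1\otimes e_1}h .
$$

**Kähler case.** The function $u_0$ is a smooth solution of the equation in Theorem B. For $\omega_u=\omega+i\partial\bar\partial u>0$, put
$$
g=\omega_u,\qquad \ell=\log\frac{\omega_u^n}{\sqrt{\lambda\Lambda}\,\omega^n},\qquad h=\operatorname{tr}_\omega\omega_u,\qquad\Pi=\frac{\omega^{-1}}h .
$$
We regard a Hermitian tensor $T^{i\bar j}$ as a real symmetric tensor, normalized by $T:\nabla^2\chi=T^{i\bar j}\chi_{i\bar j}$.

Covariant derivatives, divergences, traces and integrals refer to the Euclidean metric or to $\omega$. In both cases
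$$
Q:=g^{-1}-\Pi\ge0 .
$$
This is the Cauchy–Schwarz inequality in the real case, and the inequality $\omega_u\le h\omega$ in the Kähler case. We write $\langle\cdot,\cdot\rangle_\Pi$, $\langle\cdot,\cdot\rangle_Q$, $\langle\cdot,\cdot\rangle_g$ for the bilinear forms given by $\Pi$, $Q$, $g^{-1}$, and we set $\Delta_g\chi=g^{-1}:\nabla^2\chi$.

Let $F(\ell)=\operatorname{sgn}(\ell)(1-e^{-|\ell|})$, so that $F'=\phi$. Let $\Phi$ be the mollification of $F$ by an even nonnegative kernel supported in $[-\varepsilon,\varepsilon]$, where $0<\varepsilon\le\frac12$. Then $\Phi$ is odd, and
$$
|\Phi|\le1,\quad 0<\Phi'\le1,\quad|\Phi''|\le\Phi',\quad|\Phi'-\phi|\le\varepsilon,\quad \Phi'\ge\tfrac1{2\kappa}\ \text{ for }|\ell|\le\log\kappa .
$$
We solve
$$
u_t=v:=\Phi(\ell),\qquad u(\cdot,0)=u_0, \tag{3.1}
$$
with $u=0$ on $\partial\Omega$ in the real case.

Smooth solutions satisfy
$$
\operatorname{div}(h\Pi)=0,\quad\operatorname{div}(e^\ell g^{-1})=0,\quad\partial_t\log h=\Pi:\nabla^2v,\quad\partial_t\ell=\Delta_gv. \tag{3.2}
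$$
The second identity says that the cofactor tensor is divergence free. In the Kähler case it follows from $d\omega_u=0$.

Put $\mathcal L=\partial_t-\Phi'(\ell)\Delta_g$. Then $\mathcal Lv=0$, and $v=0$ on $\partial\Omega$ in the real case. By the maximum principle, $|\ell|\le\log\kappa$ as long as the solution exists.

We use the classical inequalities of Pogorelov and of Aubin and Yau [Y]:
$$
R_0:=\Delta_g\log h-\Pi:\nabla^2\ell\ \ge\ \begin{cases}|\nabla\log h|_Q^2&\text{(real case)},\\ -C_0\operatorname{tr}g^{-1}&\text{(Kähler case)},\end{cases}\tag{3.3}
$$
where $C_0\ge0$ depends only on the curvature of $\omega$. To check the real case, make a linear change of variables that preserves the direction $e_1$ and gives $D^2u=I$ at the point considered. Then
$$
R_0=\sum_{j,k}u_{1jk}^2-\sum_ku_{11k}^2\ge\sum_{j\ge2}u_{11j}^2 .
$$

Given a smooth weight $\psi(x,t)$, define
$$
\alpha=\log h+\psi,\qquad\beta=\ell-\alpha,\qquad R=\Delta_g\alpha-\Pi:\nabla^2\ell=R_0+\Delta_g\psi .
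$$
The quantities of Section 2 are evaluated at this pair $(\alpha,\beta)$. In particular $a=he^\psi$. From (3.2),
$$
\mathcal L\alpha=\psi_t-\Phi'R+\Phi''|\nabla\ell|_\Pi^2,\qquad \mathcal L(v^2)=-2(\Phi')^3|\nabla\ell|_g^2 .
$$
As in [PZ], a multiple of $v^2$ compensates for the lack of concavity of $\Phi$. With $A=8\kappa^2$ and $\Theta=\alpha+Av^2$, we get
$$
\mathcal L\Theta\le\psi_t-\Phi'\big(R+3|\nabla\ell|_g^2\big). \tag{3.4}
$$

**Lemma 2.** *Problem (3.1) has a smooth solution with $g>0$ for all $t\ge0$.*

*Proof.* Picard and Zhang [PZ] prove long-time existence on compact Kähler manifolds whenever the speed is a smooth function of $\omega_u^n/\omega^n$ with positive derivative. This covers the Kähler case.

Consider the real case. In this proof only, constants may depend on $u_0$, $\Omega$ and $\Phi$. Since $v(\cdot,0)$ vanishes near $\partial\Omega$, the compatibility conditions of all orders hold, and a smooth solution exists for a short time. We estimate it on a finite interval of existence, following [CNS] at the boundary.

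Comparison with multiples of $u_0$ gives $c\le|\nabla u|\le C$ on $\partial\Omega$. Hence $|\nabla u|\le C$ in $\Omega$, and the tangential part of $D^2u$ on $\partial\Omega$ lies between $cI$ and $CI$.

At a boundary point, choose coordinates in which $\Omega\subset\{x_n>0\}$ and $\partial\Omega$ is locally $x_n=\frac12\sum_{i<n}k_ix_i^2+O(|x'|^3)$. For $i<n$, the function $z=u_i+k_ix_iu_n$ satisfies $\mathcal Lz=0$. On $\partial\Omega$ we have $|z|\le C|x|^2\le Cx_n$. At $t=0$ the bound $|z|\le Cx_n$ extends to $\Omega$ by integrating along vertical segments. The maximum principle gives $|z|\le Cx_n$ at all times, so $|u_{in}|\le C$ at the boundary point. The bound on the determinant then bounds $u_{nn}$ there.

By (3.3) and (3.4) with $\psi=0$, we have $\mathcal L(\log u_{11}+Av^2)\le0$, and likewise in every direction. Thus $cI\le D^2u\le CI$ on $\overline\Omega$.

The Krylov–Safonov estimate up to the boundary [L], applied to $\mathcal Lv=0$, now gives a Hölder bound for $v$, and hence for $\det D^2u$. The global Schauder estimate for the Monge–Ampère equation [TW] bounds $u(\cdot,t)$ in $C^{2,\delta}(\overline\Omega)$ for some $\delta>0$. Since $|u_t|\le1$, interpolation gives a Hölder bound for $D^2u$ in time as well. Parabolic Schauder theory bounds all higher derivatives, so the solution continues. ∎

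## 4. Weights and a smoothing estimate

From now on $0\le t\le1$. Constants depend only on the data listed in Theorem A or B and on the exponents involved. They do not depend on $\varepsilon$, on $\tau$, or on the smoothness of $f$ and $\Omega$. Put
$$
c_0=(16A^2+8)^{-1}\le1/\kappa .
$$

In the Kähler case, take
$$
\psi=-(C_0+1)u,\qquad \Xi=1+|\nabla u|_\Pi^2 ,
$$
and integrate over $X$.

In the real case, comparison with a paraboloid gives $-u\ge2c_1$ on $\Omega'$, where $c_1=\frac14\kappa^{-1/n}\operatorname{dist}(\Omega',\partial\Omega)^2$. Put $\zeta=-u-c_1$. On $\{\zeta>0\}$ take
$$
\psi=N\log\zeta+\frac{|x|^2}2,\qquad\Xi=1+\frac1\zeta+\frac1{\zeta^2h},\qquad N=\max\Big(4n,\ \frac3{c_0},\ 6(\operatorname{diam}\Omega)^2\Big),
$$
and integrate over $\{\zeta(\cdot,t)>0\}$. Below, the functions whose integrals we differentiate and the vector fields whose divergences we integrate are $O(\zeta^{N-1})$, with first derivatives $O(\zeta^{N-2})$. Extended by zero, they are $C^1$ and compactly supported in $\Omega$. So no boundary terms occur.

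**Lemma 3.** *At each time, $a\le Ch$ and $\int(1+h)\le C$. Also $a\ge ch$ on $\Omega'$, respectively on $X$. Moreover,*
$$
R\ge c\,h^{1/n}-c_0|\nabla\alpha|_Q^2-C\,\Xi,\qquad|\psi_t|+|\nabla\psi|_\Pi^2\le C\,\Xi . \tag{4.1}
$$
*For $1\le q\le s\le q+\frac1{2n}$ and $\eta>0$,*
$$
\int a^s\,\Xi\le\eta\int a^qh^{1/n}+C_\eta . \tag{4.2}
$$

*Proof.* The bounds on the determinant give $\operatorname{tr}g^{-1}\ge c\,h^{1/n}$. Once $a\le Ch$ is known, we have $a^sh^{1/(4n)}\le\eta\,a^qh^{1/n}+C_\eta$ pointwise, by separating large and bounded values of $h$. So (4.2) will follow from
$$
\int a^s\,\Xi\le C+C\int a^sh^{1/(4n)} . \tag{4.3}
$$

*Kähler case.* Yau's $L^\infty$ estimate [Y] for $u_0$, together with $|u_t|\le1$, gives $|u|\le C$. Thus $a$ is comparable to $h$. Also $h\ge c$ by the arithmetic–geometric mean inequality. Since $\Delta_g\psi=(C_0+1)(\operatorname{tr}g^{-1}-n)$, (3.3) gives the first inequality in (4.1). The second is immediate.

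For $s\ge1$ we have
$$
\|\nabla u\|_{L^{2s}}^2\le C\|u\|_{L^\infty}\|h-n\|_{L^s}.
$$
For $s=1$ this is an integration by parts. For $s>1$ it follows from the Gagliardo–Nirenberg and Calderón–Zygmund inequalities. Therefore
$$
\int a^s\,\Xi\le C\int\big(h^s+h^{s-1}|\nabla u|^2\big)\le C\int h^s,
$$
which implies (4.3).

*Real case.* Alexandrov's estimate gives $|u|^n\le C\operatorname{dist}(x,\partial\Omega)$. So $\{\zeta>0\}$ stays a definite distance from $\partial\Omega$, and $|u|+|\nabla u|\le C$ there. Integration along lines gives $\int h\le C$. The comparisons between $a=h\zeta^Ne^{|x|^2/2}$ and $h$ follow, as does the second inequality in (4.1).

Next,
$$
\Delta_g\psi=\operatorname{tr}g^{-1}-\frac{Nn}\zeta-\frac{Nu_1^2}{\zeta^2h}-\frac{N|\nabla\zeta|_Q^2}{\zeta^2}.
$$
Since $N\nabla\zeta/\zeta=\nabla\alpha-\nabla\log h-x$,
$$
\frac{N|\nabla\zeta|_Q^2}{\zeta^2}\le\frac3N\Big(|\nabla\alpha|_Q^2+|\nabla\log h|_Q^2+|x|^2\operatorname{tr}g^{-1}\Big).
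$$
Together with (3.3) and the choice of $N$, this gives the first inequality in (4.1).

Where $a\ge1$, we have $h\ge c$ and $\zeta^{-N}\le Ch$, so $\Xi\le Ch^{1/(4n)}$. Where $a\le1$, we have $a^s\Xi\le a\,\Xi\le C(1+h)$. This proves (4.3). ∎

Write $I_q=\int a^q\,\big|_{t=0}$. This number is finite and does not depend on $\varepsilon$.

**Lemma 4.** *For $1\le q\le s\le q+\frac1{2n}$,*
$$
\int_0^1\!\!\int\Big[a^q\big(|\nabla\alpha|_g^2+|\nabla\ell|_g^2\big)+a^s\,\Xi\Big]\le C(1+I_q).
$$

*Proof.* Integrate by parts using (3.2). Then apply (3.4) and the bound $|\Phi'+\Phi''|\le2\Phi'$:
$$
\begin{aligned}
\frac d{dt}\int e^{q\Theta+\ell}
&=q\int e^{q\Theta+\ell}\Big(\mathcal L\Theta-q\Phi'|\nabla\Theta|_g^2-(\Phi'+\Phi'')\langle\nabla\Theta,\nabla\ell\rangle_g\Big)\\
&\le q\int e^{q\Theta+\ell}\Big(\psi_t-\Phi'\big[R+\tfrac12|\nabla\Theta|_g^2+|\nabla\ell|_g^2\big]\Big).
\end{aligned}
$$
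Since $|\nabla\alpha|_g^2\le2|\nabla\Theta|_g^2+8A^2|\nabla\ell|_g^2$,
$$
\tfrac12|\nabla\Theta|_g^2+|\nabla\ell|_g^2\ge2c_0\big(|\nabla\alpha|_g^2+|\nabla\ell|_g^2\big).
$$
The function $e^{q\Theta+\ell}$ is comparable to $a^q$. So (4.1), and (4.2) with $s=q$ and small $\eta$, give
$$
\frac d{dt}\int e^{q\Theta+\ell}\le C-c\int a^q\big(|\nabla\alpha|_g^2+|\nabla\ell|_g^2+h^{1/n}\big).
$$
Integrate in time and apply (4.2) once more. ∎

## 5. The monotonicity inequality

**Proposition 5.** *Let $1<p\le P$ and $\tau\in(0,\infty]$. Put*
$$
\mathcal A=aB_a\,\Pi+bB_b\,Q,\qquad\xi=Q\nabla\alpha-\Pi\nabla\beta .
$$
*Then*
$$
\begin{aligned}
\partial_tB+\operatorname{div}(H\xi-\mathcal A\nabla v)\ \ge\ &H\big(R+\kappa^{-1}|\nabla\alpha|_Q^2\big)-Ca^p\big(|\psi_t|+|\nabla\psi|_\Pi|\nabla\ell|_g\big)\\
&-C\varepsilon\,a^p\big(|\nabla\alpha|_g^2+|\nabla\ell|_g^2\big).
\end{aligned}
$$

*Proof.* At the point considered, define four vectors by
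$$
(S,Y,Z,W)=\begin{cases}\big(\Pi^{1/2}\nabla\alpha,\ \Pi^{1/2}\nabla\beta,\ Q^{1/2}\nabla\alpha,\ Q^{1/2}\nabla\beta\big)&\text{if }\ell\ge0,\\[2pt]
\big(Q^{1/2}\nabla\beta,\ Q^{1/2}\nabla\alpha,\ \Pi^{1/2}\nabla\beta,\ \Pi^{1/2}\nabla\alpha\big)&\text{if }\ell<0.\end{cases}
$$
In both cases $|Y|^2+|Z|^2=|\nabla\alpha|_Q^2+|\nabla\beta|_\Pi^2$.

*Step 1: the time derivative.* By (3.2),
$$
\operatorname{div}\Pi=-\Pi\nabla\alpha+\Pi\nabla\psi,\qquad\operatorname{div}Q=-Q\nabla\ell-\Pi\nabla\beta-\Pi\nabla\psi,
$$
$$
\alpha_t=\Pi:\nabla^2v+\psi_t,\qquad\beta_t=Q:\nabla^2v-\psi_t .
$$
Put $B_*=aB_a-bB_b$. Then $\partial_tB=\mathcal A:\nabla^2v+B_*\psi_t$, and
$$
\operatorname{div}\mathcal A=\Pi\nabla(aB_a-B)+e^\ell Q\nabla(B_b/a)+B_*\Pi\nabla\psi .
$$
Use $\nabla v=\Phi'\nabla\ell$ and the first two identities in (2.1). For either sign of $\ell$ we obtain
$$
\partial_tB-\operatorname{div}(\mathcal A\nabla v)=\Phi'G\,\mathcal Q_1+B_*\big(\psi_t-\Phi'\langle\nabla\psi,\nabla\ell\rangle_\Pi\big), \tag{5.1}
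$$
where
$$
\mathcal Q_1=(S+Y)\cdot(Y+\theta ES)+(Z+W)\cdot Z .
$$

*Step 2: the correcting divergence.* Since $\xi=g^{-1}\nabla\alpha-\Pi\nabla\ell$,
$$
\operatorname{div}\xi=R-\langle\nabla\ell,\nabla\alpha\rangle_Q-\langle\nabla\psi,\nabla\ell\rangle_\Pi .
$$
For either sign of $\ell$ we also have
$$
\begin{aligned}
\nabla\beta\cdot\xi-\langle\nabla\ell,\nabla\alpha\rangle_Q&=-|Y|^2-|Z|^2,\\
\nabla\log m\cdot\xi&=|Z|^2-S\cdot Y,\\
-\nabla|\ell|\cdot\xi&=(S+Y)\cdot Y-(Z+W)\cdot Z .
\end{aligned}
$$
At $\ell=0$ we use the expressions from the side $\ell>0$, as Lemma 1 permits. The third identity in (2.1) now gives
$$
\operatorname{div}(H\xi)=G\,\mathcal Q_2+HR-H\langle\nabla\psi,\nabla\ell\rangle_\Pi, \tag{5.2}
$$
where
$$
\mathcal Q_2=(2-\theta E)\big(|Z|^2-S\cdot Y\big)+\phi\big[(S+Y)\cdot Y-(Z+W)\cdot Z\big]-(\gamma-E)\big(|Y|^2+|Z|^2\big).
$$

*Step 3: positivity.* The terms containing $W$ cancel in $\phi\mathcal Q_1+\mathcal Q_2$. Put $\sigma=2/\theta$ and $\rho=1+\phi-\sigma$. Using $\phi+E=1$, we find
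$$
\phi\mathcal Q_1+\mathcal Q_2=\theta E\big(\phi|S|^2+\rho\,S\cdot Y\big)+(1+\phi-\gamma)|Y|^2+\big(\theta(\sigma-E)-(\gamma-E)\big)|Z|^2 .
$$
By Lemma 1, $E\le\gamma\le\sigma\le1$. Hence $\theta\ge2$, and the coefficient of $|Z|^2$ is at least $\gamma-E$.

The same inequalities give $\phi\le\rho\le2\phi$ and $1+\phi-\gamma\ge\rho$. Completing the square,
$$
\theta E\big(\phi|S|^2+\rho\,S\cdot Y\big)\ge-\frac{\theta E\rho^2}{4\phi}|Y|^2\ge-\rho\,\frac E\sigma\,|Y|^2 .
$$
Finally, $\rho(1-E/\sigma)\ge\phi(\sigma-E)\ge\kappa^{-1}(\gamma-E)$. Therefore
$$
G(\phi\mathcal Q_1+\mathcal Q_2)\ge\kappa^{-1}H\big(|Y|^2+|Z|^2\big)\ge\kappa^{-1}H|\nabla\alpha|_Q^2 .
$$

Add (5.1) and (5.2). The proposition follows from the last inequality and the bounds
$$
|\Phi'-\phi|\le\varepsilon,\qquad G+H+|B_*|\le Ca^p,\qquad|\mathcal Q_1|\le C\big(|\nabla\alpha|_g^2+|\nabla\ell|_g^2\big).\qquad∎
$$

## 6. Proof of Theorems A and B

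**Smooth data.** Let $1\le q<p\le\min(P,\,q+\frac1{4n})$, and let $B$ correspond to $p$ and any $\tau\in(0,\infty]$. We claim that
$$
\int B\,\Big|_{t=0}\le C(1+I_q). \tag{6.1}
$$

Integrate Proposition 5 in space. Use $0\le H\le Ca^p$, $c_0\le1/\kappa$, (4.1), and
$$
a^p\,\Xi^{1/2}|\nabla\ell|_g\le a^q|\nabla\ell|_g^2+a^{2p-q}\,\Xi .
$$
The result is
$$
-\frac d{dt}\int B\le C\int\Big(a^p\Xi+a^{2p-q}\Xi+a^q|\nabla\ell|_g^2\Big)+C\varepsilon\int a^p\big(|\nabla\alpha|_g^2+|\nabla\ell|_g^2\big).
$$
Integrate from $0$ to $t$, then average over $t\in(0,1)$, using $B\le Ca^p\Xi$. Both $p$ and $2p-q$ lie in $[q,q+\frac1{2n}]$. So Lemma 4, with exponent $p$ for the last term and exponent $q$ for all the others, gives
$$
\int B\,\Big|_{t=0}\le C(1+I_q)+C\varepsilon(1+I_p).
$$
The quantities at $t=0$ do not depend on $\varepsilon$. Letting $\varepsilon\to0$ proves (6.1).

Choose $1=p_0<p_1<\dots<p_J=P$ with steps at most $\frac1{4n}$. Lemma 3 gives $I_1\le C$. By (6.1) with $\tau=\infty$ and Lemma 1(3), we obtain $I_{p_j}\le C$ successively for all $j<J$.

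In the last step take $p=P$ and $\tau<\infty$. Then (6.1) and Lemma 1(2), (4) give
$$
\tau^{P-1}\int_{\{a\ge2\kappa\tau\}}a\le C\qquad\text{at }t=0 .
$$
Since $a\ge ch$ on $\Omega'$, the initial function $u_0$ satisfies
$$
\int_{\Omega'}(h-\tau)_+\le C\tau^{1-P}\qquad\text{for all }\tau>0. \tag{6.2}
$$
In the Kähler case the same holds with $X$ in place of $\Omega'$. On these sets, (6.2) implies $|\{h>2\tau\}|\le C\tau^{-P}$, and hence bounds $h$ in $L^p$ for $p<P$. The left side of (6.2) is convex in $h$, so (6.2) is preserved under weak limits in $L^p$.

**Proof of Theorem A.** Normalize so that $1/\kappa\le f\le\kappa$. Choose smooth uniformly convex domains $\Omega_k\uparrow\Omega$. Choose smooth $f_k$ with the same bounds as $f$, equal to $1$ near $\partial\Omega_k$, and converging to $f$ in $L^1_{\rm loc}$.

The corresponding solutions are smooth up to the boundary [CNS] and converge locally uniformly to $u$. They satisfy (6.2) uniformly, in each coordinate direction. For convex functions $|D^2u|\le\sum_iu_{ii}$, so the Hessians converge weakly in $L^p(\Omega')$ for $1<p<P$. Thus each $u_{ii}$ satisfies (6.2), and the theorem follows. ∎

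**Proof of Theorem B.** Smooth $f$ by the heat semigroup of $\omega$. This preserves its bounds and its integral. The corresponding smooth solutions exist by [Y] and converge uniformly to $u$ by Kołodziej's stability theorem [K].

Passing to the limit in (6.2) bounds $\operatorname{tr}_\omega\omega_u=n+\Delta_\omega u$ in $L^{P,\infty}(X)$. The operator $\nabla^2\Delta_\omega^{-1}$ is bounded on $L^r$ for $1<r<\infty$, and hence on $L^{P,\infty}$ by real interpolation. This gives the theorem. ∎

## 7. Proof of Theorem C

Write $\mu_y$ for the Monge–Ampère measure of a convex function $y$. We use two facts.

**(i)** If convex functions $y_1\le y_2$ in $C(\overline\Omega)$ vanish on $\partial\Omega$, then $\mu_{y_1}(\Omega)\ge\mu_{y_2}(\Omega)$.

**(ii)** ([DF2, Lemma 3.1].) Let $y_1,y_2\in C(\overline\Omega)$ be strictly convex, with $\mu_{y_i}=k_i\,dx$. Let $\Gamma$ be the convex envelope of $y_1-y_2$. Then
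$$
\mu_\Gamma\le\big(k_1^{1/n}-k_2^{1/n}\big)^n\,\mathbf 1_{\{\Gamma=y_1-y_2\}}\,dx .
$$

By comparing both $u$ and $\tilde u$ with the solution for $\max(f,\tilde f)$, we may assume $\tilde f\le f$. Then $u\le\tilde u$. Let $\delta=\int_\Omega(f-\tilde f)$, which we may assume positive. Fix $0<\varepsilon\le\varepsilon_1:=\frac12\min(1,\lambda)$.

*Step 1: an obstacle problem.* Let $z$ be the supremum of all convex $y\in C(\overline\Omega)$ with $y\le\tilde u$ and $\mu_y\ge(f-\varepsilon)\,dx$. Then $u\le z\le\tilde u$.

This class is closed under maxima, and Monge–Ampère measures are weakly continuous under locally uniform convergence. Hence $\mu_z\ge(f-\varepsilon)\,dx$. Equality holds on the open set $O=\{z<\tilde u\}$, by Perron's argument of replacing $z$ in a small ball by the solution with the same boundary values. At points outside $O$ we have $\partial z\subset\partial\tilde u$, so $\mu_z\le\tilde f\,dx$ there.

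Consequently $\mu_z=k\,dx$, with $f-\varepsilon\le k\le f$, and $k=f-\varepsilon$ on $O$. By (i), $\int k\ge\int\tilde f$. Therefore
$$
\varepsilon|O|\le\int_\Omega(f-k)\le\delta . \tag{7.1}
$$

*Step 2: the contact set.* Both $u$ and $z$ are strictly convex by [C1]. Let $\Gamma$ be the convex envelope of $u-(1-\varepsilon)z$, and let $K\subset\Omega$ be its contact set. Since $u\le u-(1-\varepsilon)z\le\varepsilon z$, we have $u\le\Gamma\le\varepsilon z$. By (i), (ii) and $0\le f-k\le\varepsilon$,
$$
\varepsilon^n\int_\Omega k\le\int_K\big(\varepsilon k^{1/n}+f^{1/n}-k^{1/n}\big)^n\le\varepsilon^n\int_Kk+C\varepsilon^{n-1}\int_\Omega(f-k).
$$
With (7.1) and $k\ge\lambda/2$, this gives $|\Omega\setminus K|\le C\delta/\varepsilon$.

Almost everywhere on $K$ we have $D^2u\ge(1-\varepsilon)D^2z$. The eigenvalues of $(D^2z)^{-1}D^2u$ are thus at least $1-\varepsilon$, and their product is $f/k\le1+C\varepsilon$. So they all lie in $[1-\varepsilon,1+C\varepsilon]$. Moreover $D^2z=D^2\tilde u$ almost everywhere outside $O$. We conclude that
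$$
|D^2u-D^2\tilde u|\le C\varepsilon|D^2\tilde u|\quad\text{outside a set of measure at most }C\delta/\varepsilon . \tag{7.2}
$$

*Step 3: integration.* Let $\nu(s)=|\{x\in\Omega':|D^2u-D^2\tilde u|>s\}|$. By Theorem A and (7.2),
$$
\nu(s)\le Cs^{-P}\qquad\text{and}\qquad\nu(s)\le C\delta/\varepsilon+C(\varepsilon/s)^P .
$$
For $s\le s_0:=\delta^{-1/P}$, choose $\varepsilon=\varepsilon_1(\delta s^P)^{1/(P+1)}$. This gives $\nu(s)\le C(\delta/s)^{P/(P+1)}$. Hence
$$
\int_0^\infty s^{p-1}\nu(s)\,ds\le C\int_0^{s_0}s^{p-1}\Big(\frac\delta s\Big)^{\frac P{P+1}}ds+C\int_{s_0}^\infty s^{p-1-P}\,ds\le C\delta^{1-p/P}.\qquad∎
$$

## 8. Optimality

We use a staircase laminate in the sense of Faraco [Fa]. The optimality of Theorem A already follows from the planar example of this type in [LYYZ]. We give the construction because its finite stages also prove the optimality of Theorem C. Normalize the bounds to $[1/\kappa,\kappa]$.

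**Splitting.** Suppose a smooth function has constant Hessian $\mu D'+(1-\mu)D''$ on a bounded open set $U$, where $0<\mu<1$ and $D'-D''$ is a multiple of $e_i\otimes e_i$. Given $\eta>0$, we can add a function in $C_c^\infty(U)$ of supremum norm at most $\eta$ so that:

- the new Hessian on $U$ stays within $\eta$ of the segment $[D',D'']$;
- it equals $D'$ and $D''$ on open subsets whose relative measures are within $\eta$ of $\mu$ and $1-\mu$.

Indeed, add $k^{-2}\vartheta(x)\chi(kx_i)$ with $k$ large. Here $0\le\vartheta\le1$ is a cutoff, and $\chi$ is a smooth periodic function whose second derivative lies between the two required values and equals them outside short transition intervals.

**The staircase.** Write $D(s,t)=\operatorname{diag}(s,t,1,\dots,1)$ and $\kappa_j=\kappa-1/j$. Fix a large integer $j_0$. Let $u^{(j_0)}$ be a quadratic polynomial with Hessian $D(j_0,1/j_0)$ that vanishes on the boundary of an ellipsoid $\Omega$. Let $U_{j_0}\Subset\Omega$ be a cube.

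Suppose $D^2u^{(j)}=D(j,1/j)$ on an open set $U_j$. Perform two successive splittings, the second on the set where the first produces $D(j+1,1/j)$:
$$
\begin{aligned}
D\big(j,\tfrac1j\big)\ &\longrightarrow\ D\big(j+1,\tfrac1j\big)\ \text{ and }\ D\big(\tfrac j{\kappa_j},\tfrac1j\big),\\
D\big(j+1,\tfrac1j\big)\ &\longrightarrow\ D\big(j+1,\tfrac1{j+1}\big)\ \text{ and }\ D\big(j+1,\tfrac{\kappa_j}{j+1}\big).
\end{aligned}
$$
Call the result $u^{(j+1)}$. Let $U_{j+1}$ and $V_j$ be the open sets corresponding, in order, to the two matrices produced by the second splitting.

Both segments consist of positive matrices with determinant in $[1/\kappa_j,\kappa_j]$. So for sufficiently small $\eta\le j^{-2}$, the function $u^{(j+1)}$ is convex and its Hessian determinant lies in $[1/\kappa,\kappa]$.

The weights of the first-listed matrices in the two splittings are
$$
1-\frac{\kappa}{(\kappa-1)j}+O(j^{-2})\qquad\text{and}\qquad1-\frac1{(\kappa-1)j}+O(j^{-2}).
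$$
Thus $|U_{j+1}|/|U_j|=1-P/j+O(j^{-2})$. It follows that
$$
|U_j|\asymp j^{-P},\qquad|V_j|\asymp j^{-P-1}.
$$

**Theorem A is optimal.** The functions $u^{(j)}$ converge uniformly to a solution $u$ of (1.1). The sets $V_j$ are disjoint and are never modified again, so $u_{11}=j+1$ on $V_j$. Hence
$$
\int_{U_{j_0}}u_{11}^P\ge c\sum_j\frac1j=\infty .
$$

**Theorem B is optimal.** Extend $u-u^{(j_0)}$ periodically from the cube $U_{j_0}$. Regard it as a function of $\operatorname{Re}z$ on a complex torus with the flat Kähler form $\omega=i\partial\bar\partial\,[u^{(j_0)}(\operatorname{Re}z)]$. Its complex Monge–Ampère density is $\det D^2u\in[1/\kappa,\kappa]$, and its Hessian is not in $L^P$.

**Theorem C is optimal.** The smooth solutions $u^{(j)}$ and $u^{(2j)}$ differ only on $U_j$. Their densities are therefore at $L^1$ distance at most $Cj^{-P}$. On $U_{2j}$ their second derivatives in the direction $e_1$ differ by $j$. Hence
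$$
\|D^2u^{(2j)}-D^2u^{(j)}\|_{L^p(U_{j_0})}\ge c\,j^{1-P/p}=c\,(j^{-P})^{\frac1p-\frac1P}.
$$
So the exponent $1/p-1/P$ cannot be increased, and for $p=P$ there is no uniform modulus of continuity.
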